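\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\mathbb{Q}_{\ell}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\IC}{\mathit{IC}}
\newcommand{\BM}{\mathrm{BM}}

\begin{document}

\title[Subvarieties of the moduli space of abelian varieties]
{The $\QQ$-Picard group of subvarieties of \\ the moduli space of abelian varieties}
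\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every characteristic, the Hodge class generates the $\QQ$-Picard group of each normal subvariety of codimension at most $(g-4)/6$ in the moduli space $A_g$ of principally polarized abelian varieties. We also show that Borel's stability and vanishing theorems hold for all smooth subvarieties of small codimension. Both results follow from a theorem of Barth type whose hypothesis on the ambient variety is that its cohomology ring is a polynomial ring in low degrees. No positivity of tangent or normal bundles is required.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an algebraically closed field $k$ and a prime $\ell$ invertible in $k$. For $m \geq 3$ invertible in $k$, let $A_{g,m}$ be the moduli space of principally polarized abelian varieties of dimension $g$ over $k$ with a symplectic level $m$ structure. Let $A_g$ be the coarse moduli space without level structure, and $\lambda$ the Hodge class.

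In low degrees, the classical moduli spaces carry only tautological classes. For curves, this is due to Harer and to Madsen--Weiss \cite{MW}. Moriwaki \cite{Mo} showed that in any characteristic the $\QQ$-Picard group of the moduli space of stable curves is tautological, and that the cycle map identifies its $\Ql$-span with the second cohomology. For abelian varieties, it is due to Borel \cite{Bo}. We ask whether this property passes to \emph{arbitrary subvarieties} of small codimension. Such a subvariety has no modular description, and in characteristic $p$ it need not lift to characteristic zero. For abelian varieties, the answer is yes.

\begin{TheoremA}[cf. Theorem~\ref{thm:Ag}]
Let $Z$ be a closed subvariety of codimension $c \geq 1$ in $A_{g,m}$.
\begin{enumerate}
\item If $Z$ is normal and $6c+4 \leq g$, then $\Pic(Z) \otimes \QQ = \QQ\lambda$. The same holds for normal subvarieties of $A_g$.
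\item If $Z$ is smooth and $(c+1)i+4c < g$, then
$H^i_{et}(A_{g,m},\Ql) \to H^i_{et}(Z,\Ql)$ is bijective.
\item If $Z$ is smooth and $2i+4c<g$, then $H^i_{et}(Z,V)=0$ for the local system $V$ attached to any non-trivial irreducible representation of $\Sp_{2g}$.
\end{enumerate}
\end{TheoremA}

In particular, for smooth $Z$ with $6c+4 \leq g$, the cycle map $\Pic(Z)\otimes\Ql \to H^2_{et}(Z,\Ql)$ is an isomorphism. For fixed $i$, the permitted codimension is linear in $g$, and this is the right order of magnitude (Remark~\ref{rem:sharp}).

For subvarieties of projective space, the corresponding statements are the theorems of Barth and Larsen \cite{Ba}, \cite{La}; see Lyubeznik \cite{Ly} for \'etale cohomology and singular subvarieties. They have been extended to homogeneous spaces by Sommese \cite{So}, Debarre \cite{De} and others. Those extensions use a transitive group action, or the positivity of normal bundles which it provides. Neither is available on $A_{g,m}$, which over $\CC$ has non-positive curvature. The Lefschetz theorems known for Shimura varieties, such as those in \cite{Ve} and \cite{BC}, concern mainly the injectivity of restriction to the Hecke translates of a subvariety. The point of Theorem~A is surjectivity. We deduce it from the following general result.

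\begin{TheoremB}[cf. Theorem~\ref{thm:coh}]
Let $X$ be a smooth projective variety over $k$ whose cohomology ring agrees, up to degree $N$, with a polynomial ring on generators of even degree. Let $Z \subset X$ be a smooth subvariety of codimension $c \geq 1$. Then $H^i_{et}(X,\Ql) \to H^i_{et}(Z,\Ql)$ is bijective for all $i \leq \dim Z$ with $(c+1)i+4c \leq N$.
\end{TheoremB}

Theorem~\ref{thm:coh} also allows $Z$ to have arbitrary singularities, and $X$ to have a boundary of large codimension.

The proof runs as follows. Let $e$ be the class of $Z$, and $\gamma$ the Gysin map from $H^*(Z)$ to $H^*(X)$. The self-intersection formula says that $\alpha \mapsto \gamma(\alpha)/e$ is multiplicative. Hence the powers of the rational function $\gamma(\alpha)/e$ have the common denominator $e$. In a polynomial ring, this forces $\gamma(\alpha)/e$ to be a polynomial, that is, a class $\tau$ on $X$. The hard Lefschetz theorem on $Z$ then gives $\alpha = \tau|_Z$.

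The combination of the Gysin map with the hard Lefschetz theorem goes back to Hartshorne's proof of Barth's theorem \cite{Ha}, where $e$ is a multiple of a power of the hyperplane class. Arrondo and Caravantes \cite{AC} used the self-intersection formula and the Hodge index theorem in a related way, for divisors on subvarieties of certain Grassmannians and products of projective spaces. The new step is the divisibility of $\gamma(\alpha)$ by $e$, which needs no information on $e$ except that it is non-zero.

Our method does not give the analogue of Theorem~A for the moduli space of curves. The appendix records the part of the argument which remains valid there.

\section{Notations and conventions}

\subsection{}
A variety is an integral separated scheme of finite type over $k$. Subvarieties are closed unless we say otherwise. We write $Z^{\nu}$ for the normalization of $Z$, $Z_{reg}$ for its smooth locus, and $\Pic(Z)_{\QQ}$ for $\Pic(Z)\otimes\QQ$. Cohomology is \'etale cohomology, with coefficients in $\Ql$ if none are indicated, and $H^{\BM}_*$ is Borel--Moore homology. We fix an isomorphism $\ZZ_{\ell}(1)\simeq\ZZ_{\ell}$ and omit Tate twists. A lisse $\Ql$-sheaf is called \emph{geometric} if it is a direct summand of $R^j\pi_*\Ql$ for a smooth projective morphism $\pi$.

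\subsection{}\label{ss:poly}
We say that $H^*(X)$ is \emph{polynomial up to degree $N$} if there are a polynomial ring $R$ over $\Ql$, on finitely many generators of positive even degree, and a homomorphism of graded algebras $R \to H^*(X)$ which is bijective in degrees $\leq N$. In that case $H^i(X)=0$ for odd $i \leq N$, and the product of two non-zero homogeneous classes is non-zero if its degree is at most $N$.

\subsection{}\label{ss:support}
Let $X$ be a smooth variety of dimension $d$, $Z$ a subvariety of codimension $c$, and $V$, $W$ lisse sheaves on $X$. We identify $H^j_Z(X,V)$ with $H^{\BM}_{2d-j}(Z,V)$, and denote by $\iota : H^j_Z(X,V) \to H^j(X,V)$ the map which forgets the support. There is a product
\[
H^i(Z,V)\times H^j_Z(X,W) \to H^{i+j}_Z(X,V\otimes W),
\]
and it satisfies the projection formula
\begin{equation}\label{eq:proj}
\iota(x|_Z\cdot y)=x\cdot\iota(y) \qquad (x \in H^i(X,V),\ y \in H^j_Z(X,W)).
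\end{equation}
When $W=V^{\vee}$, we compose products with $V \otimes V^{\vee}\to\Ql$. Let $[Z]\in H^{2c}_Z(X)$ be the fundamental class. We set
\[
e=\iota([Z])\in H^{2c}(X), \qquad
\gamma(\alpha)=\iota(\alpha\cdot[Z])\in H^{i+2c}(X,V) \quad (\alpha\in H^i(Z,V)).
\]
By \eqref{eq:proj}, $\gamma(x|_Z)=ex$.

\subsection{}\label{ss:IH}
Let $Z$ be a variety of dimension $n$, and $V$ a geometric lisse sheaf on a dense open subset. The intersection cohomology $\IH^i(Z,V)$ is indexed so as to agree with $H^i(Z,V)$ when $Z$ is smooth and $V$ is lisse on $Z$. We use the following facts from \cite{BBD}.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Verdier duality gives a product
\[
\IH^i(Z,V)\times \IH^j(Z,V^{\vee})\to H^{\BM}_{2n-i-j}(Z),
\]
compatible with restriction to open subsets. If $V$ is lisse on $Z$, the cap product with $[Z]$ factors as
\[
H^i(Z,V)\to \IH^i(Z,V)\to H^{\BM}_{2n-i}(Z,V).
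\]
In that case the product of the image of $\alpha \in H^i(Z,V)$ with $y \in \IH^j(Z,V^{\vee})$ is the cap product of $\alpha$ with the image of $y$.
\item If $U\subset Z$ is open and $\dim(Z\setminus U)\leq n-s$, then $\IH^i(Z,V)\to \IH^i(U,V)$ is bijective for $i<s$. This is the cosupport condition on the intersection complex.
\item If $Z$ is projective, $h$ is an ample class and $i\leq n$, then $(x,y)\mapsto\deg(h^{n-i}\cap(x\cdot y))$ is a perfect pairing between $\IH^i(Z,V)$ and $\IH^i(Z,V^{\vee})$. This is duality together with the hard Lefschetz theorem \cite[5.4.10 and \S6]{BBD}.
\end{enumerate}

\subsection{}\label{ss:boundary}
In Sections~\ref{sec:coh} and \ref{sec:pic}, $X$ is a smooth dense open subset of a projective variety $\bar{X}$. We fix a very ample line bundle $H$ on $\bar{X}$, and put $h=c_1(H)$ and
\[
b=\dim X-\dim(\bar{X}\setminus X),
\]
where $\dim\emptyset=-1$. Thus $b=\dim X+1$ when $X$ is projective.

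\section{Comparison of cohomology groups}\label{sec:coh}

The following theorem is the basis of everything else in this paper.

\begin{Theorem}\label{thm:coh}
Let $X$ be as in \S\ref{ss:boundary}, and assume that $H^*(X)$ is polynomial up to degree $N$. Let $Z\subset X$ be any subvariety of codimension $c\geq 1$, and $i \geq 0$ an integer with $i+c<b$.
\begin{enumerate}
\item If $(c+1)i+4c\leq N$, then $H^i(X)\to \IH^i(Z)$ is injective, and it has the same image as $H^i(Z)\to \IH^i(Z)$.
\item If $2i+4c\leq N$ and $V$ is a geometric lisse sheaf on $X$ with $H^{i+2c}(X,V)=0$, then $H^i(Z,V)\to \IH^i(Z,V)$ is zero.
\end{enumerate}
In particular, if $Z$ is smooth, then $H^i(X)\simeq H^i(Z)$ in case \textup{(1)}, and $H^i(Z,V)=0$ in case \textup{(2)}.
\end{Theorem}

The proof rests on three lemmas. The first two hold for any smooth variety $X$.

\begin{Lemma}\label{lem:key}
For $\alpha\in H^*(Z,V)$ and $y\in H^*_Z(X,V^{\vee})$, we have
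\[
\gamma(\alpha)\cdot\iota(y)=e\cdot\iota(\alpha\cdot y)\quad\text{in $H^*(X)$}.
\]
\end{Lemma}

\begin{proof}
Let $u:Z\to X$ be the inclusion. The map $z\mapsto\iota(z)|_Z$ from $H^*_Z(X,V)$ to $H^*(Z,V)$ is induced by the morphism $u^!\Ql\to u^*\Ql$ of complexes on $Z$, tensored with $V|_Z$. It therefore commutes with multiplication by cohomology classes of $Z$. Applying this to $\alpha\cdot[Z]$, we obtain the self-intersection formula
\[
\gamma(\alpha)|_Z=\alpha\cdot e|_Z ,
\]
with no smoothness assumption on $Z$. As $e$ has even degree, two applications of \eqref{eq:proj} give
\[
\gamma(\alpha)\cdot\iota(y)=\iota(\gamma(\alpha)|_Z\cdot y)=\iota(e|_Z\cdot\alpha\cdot y)=e\cdot\iota(\alpha\cdot y). \qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:div}
Assume that $H^*(X)$ is polynomial up to degree $N$, that $e\neq0$, and that $(c+1)i+4c\leq N$. Then, for each $\alpha\in H^i(Z)$, there is a unique $\tau\in H^i(X)$ with $\gamma(\alpha)=e\tau$.
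\end{Lemma}

\begin{proof}
Put $\beta_j=\gamma(\alpha^j)$. Lemma~\ref{lem:key} with $y=\alpha^j\cdot[Z]$ shows that
\[
\beta_1\beta_j=e\beta_{j+1}\qquad(1\leq j\leq c).
\]
These identities have degree $(j+1)i+4c\leq N$. So we may regard $e,\beta_1,\dots,\beta_{c+1}$ as elements of the polynomial ring $R$ of \S\ref{ss:poly}, and the identities hold in $R$. Combining them in $R$, we get
\[
\beta_1^{\,c+1}=e^{c}\beta_{c+1}.
\]
Let $\pi$ be an irreducible factor of $e$, $v$ the corresponding valuation, and $a=v(e)$. The polynomial $\pi$ is homogeneous of degree at least $2$, and $e$ has degree $2c$. Hence $a\leq c$, and
\[
v(\beta_1)\geq\frac{ca}{c+1}=a-\frac{a}{c+1}>a-1 .
\]
So $v(\beta_1)\geq v(e)$ for every such $\pi$, which means that $e$ divides $\beta_1$. The quotient $\tau$ is homogeneous of degree $i$, and it is unique because $R$ is a domain.
\end{proof}

\begin{Lemma}\label{lem:nondeg}
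Let $X$ be as in \S\ref{ss:boundary}, $V$ a geometric lisse sheaf on $X$, and $i+c<b$. If $\alpha\in H^i(Z,V)$ has non-zero image in $\IH^i(Z,V)$, then $\iota(\alpha\cdot y)\neq0$ for some $y\in H^{i+2c}_Z(X,V^{\vee})$. In particular, $e\neq0$ whenever $c<b$.
\end{Lemma}

\begin{proof}
Let $n=\dim Z$, let $\bar{Z}$ be the closure of $Z$ in $\bar{X}$, and put $\partial=\bar{X}\setminus X$. The hypothesis $i+c<b$ says that
\begin{equation}\label{eq:dim}
\dim\partial<n-i .
\end{equation}
In particular, $i\leq n$. By \S\ref{ss:IH}(b), the image of $\alpha$ is the restriction of a non-zero class $\bar{\alpha}\in \IH^i(\bar{Z},V)$. By \S\ref{ss:IH}(c), there is $\bar{y}\in \IH^i(\bar{Z},V^{\vee})$ such that
\[
z=\bar{\alpha}\cdot\bar{y}\in H^{\BM}_{2n-2i}(\bar{Z})
\quad\text{satisfies}\quad \deg(h^{n-i}\cap z)\neq0 .
\]
Since $h$ is a class on $\bar{X}$, the image of $z$ in $H^{\BM}_{2n-2i}(\bar{X})$ is non-zero. By \eqref{eq:dim}, $H^{\BM}_{2n-2i}(\partial)=0$, so that the restriction map
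\[
H^{\BM}_{2n-2i}(\bar{X})\to H^{\BM}_{2n-2i}(X)=H^{2i+2c}(X)
\]
is injective. Let $y$ be the image of $\bar{y}$ in $H^{\BM}_{2n-i}(Z,V^{\vee})=H^{i+2c}_Z(X,V^{\vee})$. By \S\ref{ss:IH}(a), the image of $z$ in $H^{2i+2c}(X)$ is $\iota(\alpha\cdot y)$, which is therefore non-zero.

For the last assertion, take $i=0$, $V=\Ql$ and $\alpha=1$, and note that $[Z]$ spans $H^{2c}_Z(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
By Lemma~\ref{lem:nondeg}, $e\neq0$. In both cases $2i+4c\leq N$, because $c\geq1$. We first show the following, for any geometric lisse sheaf $V$ on $X$:
\begin{equation}\label{eq:ker}
\text{if $\alpha\in H^i(Z,V)$ and $\gamma(\alpha)=0$, then $\alpha$ maps to zero in $\IH^i(Z,V)$.}
\end{equation}
Indeed, Lemma~\ref{lem:key} gives $e\cdot\iota(\alpha\cdot y)=0$ for every $y\in H^{i+2c}_Z(X,V^{\vee})$. This product has degree $2i+4c\leq N$, so $\iota(\alpha\cdot y)=0$ by \S\ref{ss:poly}. Now \eqref{eq:ker} follows from Lemma~\ref{lem:nondeg}.

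Assertion (2) is immediate from \eqref{eq:ker}, since $\gamma(\alpha)$ lies in $H^{i+2c}(X,V)=0$.

For (1), let $\alpha\in H^i(Z)$, and take $\tau$ as in Lemma~\ref{lem:div}. Then $\gamma(\alpha-\tau|_Z)=0$, so $\alpha$ and $\tau$ have the same image in $\IH^i(Z)$ by \eqref{eq:ker}. Finally, suppose that $x\in H^i(X)$ maps to zero in $\IH^i(Z)$. Then $x|_Z\cdot[Z]=0$ by \S\ref{ss:IH}(a). Hence $ex=0$, and so $x=0$.
\end{proof}

\section{Comparison of $\QQ$-Picard groups}\label{sec:pic}

We now pass from cohomology classes to line bundles.

\begin{Theorem}\label{thm:pic}
Let $X$ be as in \S\ref{ss:boundary}, and $Z\subset X$ any subvariety of codimension $c\geq1$. Assume that $H^*(X)$ is polynomial up to degree $6c+2$, and that $b\geq6c+4$. Let $M_1,\dots,M_r$ be line bundles on $X$, one of which is $H|_X$, whose classes span $H^2(X)$. Then the image of $\Pic(Z)_{\QQ}\to\Pic(Z^{\nu})_{\QQ}$ is spanned by $M_1,\dots,M_r$. In particular, these span $\Pic(Z)_{\QQ}$ if $Z$ is normal.
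\end{Theorem}

We treat the projective case first, and then reduce to it by cutting with hyperplanes.

\begin{Lemma}\label{lem:projective}
Theorem~\textup{\ref{thm:pic}} holds if $X$ is projective.
\end{Lemma}

\begin{proof}
Here $n=\dim Z\geq5c+3$, and Theorem~\ref{thm:coh}(1) applies with $i=1$ and $i=2$.

Let $L\in\Pic(Z)$. There are $a_j\in\Ql$ such that $c_1(L)=\sum a_jc_1(M_j)$ in $\IH^2(Z)$. By \S\ref{ss:IH}(a),
\[
(L\cdot D\cdot H^{n-2})=\sum_j a_j\,(M_j\cdot D\cdot H^{n-2})\quad\text{for all $D\in\Pic(Z)$},
\]
where the intersection numbers are taken on $Z$. These linear equations in the $a_j$ have integer coefficients, so they also have a rational solution. After replacing $L$ by a power, twisted by powers of the $M_j$, we may thus assume that
\[
(L\cdot H^{n-1})=(L^2\cdot H^{n-2})=0 .
\]
On an irreducible projective scheme of dimension at least $2$, these two equations imply that a power of $L$ is algebraically equivalent to zero; this is the Hodge index theorem in the form \cite[Theorem~9.6.3]{Kl}. So a power of $L$ is a point of $P=(\Pic^0_Z)_{red}$.

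It remains to show that the image $B$ of $P$ in $(\Pic^0_{Z^{\nu}})_{red}$ is zero. As $Z^{\nu}$ is normal and projective, $B$ is an abelian variety. The surjection $P\to B$ induces a surjection on rational $\ell$-adic Tate modules, because its kernel has finitely many components and an $\ell$-divisible identity component. By the Kummer sequence, the rational Tate module of $B$ is therefore contained in the image of $H^1(Z)\to H^1(Z^{\nu})$.

Since $H^1(X)=0$, the map $H^1(Z)\to \IH^1(Z)$ is zero by Theorem~\ref{thm:coh}(1). Hence so is $H^1(Z)\to H^1(Z_{reg})$. On the other hand, $H^1(Z^{\nu})\to H^1(Z_{reg})$ is injective, since the fundamental group of a dense open subset of a normal variety surjects onto that of the variety. Thus $H^1(Z)\to H^1(Z^{\nu})$ is zero, and $B=0$.
\end{proof}

\begin{Lemma}\label{lem:pencil}
Let $Z$ be a locally closed subvariety of a projective space, of dimension $n\geq3$. Take a general pencil of hyperplanes with parameter $t$. Let $K$ be an algebraic closure of $k(t)$, and $Z_1$ the section of $Z_K$ by the generic member of the pencil. If $L\in\Pic(Z)$ is torsion on $Z_1^{\nu}$, then $L$ is a rational multiple of $\OO(1)$ in $\Pic(Z^{\nu})_{\QQ}$.
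\end{Lemma}

\begin{proof}
This is a classical argument. Let $\bar{Z}$ be the closure of $Z$, and $S$ its intersection with the axis of the pencil. By Bertini's theorems \cite{Jo}, $Z_1$ is a variety, $S$ is irreducible of dimension $n-2$, and the axis meets $Z_{reg}$ transversally at a general point of $S$.

Let $\bar{Z}_a$ be any member of the pencil on $\bar{Z}$, where $a\in\PP^1(k)$. Each component of $\bar{Z}_a$ meets a second member in a subset of $S$ of dimension $n-2$, and so contains $S$. But $\bar{Z}_a$ is smooth at a general point of $S$. Hence $\bar{Z}_a$ is irreducible and generically reduced, and its generic point lies in $Z_{reg}$. The pull-back $E_a$ of $\bar{Z}_a$ to $Z^{\nu}$ is thus a prime divisor of class $\OO(1)$.

Let $s$ be a non-zero rational section of $L$. By hypothesis, there are $q\geq1$ and a rational function $\varphi$ on $Z_1$ such that $\varphi s^{q}$ trivializes $L^{q}$ on $Z_1^{\nu}$. The function $\varphi$ lies in a finite extension $F$ of $k(Z)$. Put
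\[
s'=\operatorname{Nm}_{F/k(Z)}(\varphi)\,s^{q[F:k(Z)]}.
\]
Let $E$ be a prime divisor of $Z^{\nu}$ different from all the $E_a$. Then $t$ is not constant on $E$, so the valuation of $E$ is trivial on $k(t)$. Every extension of this valuation to the function field of $Z_1$ therefore has a center on $Z_1^{\nu}$, and $\varphi s^q$ has order zero with respect to it. Taking the norm, we see that $s'$ has order zero along $E$. Thus the divisor of $s'$ on $Z^{\nu}$ is a linear combination of the $E_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pic}]
We use induction on $\dim X$, over all algebraically closed fields at once. By Lemma~\ref{lem:projective}, we may assume that $X\neq\bar{X}$. Then $\dim X\geq b\geq6c+4$, and in particular $\dim Z\geq3$.

Embed $\bar{X}$ by $H$ and choose a general pencil of hyperplanes. Let $Z_1\subset X_1\subset\bar{X}_1$ be the sections by its generic member, over the field $K$ of Lemma~\ref{lem:pencil}. By Bertini's theorems, $X_1$ is a smooth variety and $Z_1$ is a subvariety of codimension $c$. The dimension of the boundary drops by one, so $b$ is unchanged.

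Deligne's weak Lefschetz theorem for general hyperplane sections of a smooth quasi-projective variety \cite[Appendix]{Ka} states that $H^i(X)\to H^i(X_1)$ is bijective for $i\leq\dim X-2$. This covers all $i\leq6c+2$. So $X_1$, $Z_1$ and the restrictions of the $M_j$ satisfy the hypotheses of the theorem.

Let $L\in\Pic(Z)$. By induction, some power of $L$, twisted by powers of the $M_j$, is trivial on $Z_1^{\nu}$. By Lemma~\ref{lem:pencil}, this twisted power is a rational multiple of $H$ on $Z^{\nu}$.
\end{proof}

\section{Subvarieties of the moduli space of abelian varieties}

Let $m\geq3$ be invertible in $k$. Level structures are taken with respect to a fixed primitive $m$-th root of unity, so that $A_{g,m}$ is a smooth variety. Let $\mathbb{E}$ be the Hodge bundle, and $\lambda=\det\mathbb{E}$. An irreducible algebraic representation of $\Sp_{2g}$ defines a lisse sheaf on $A_{g,m}$. This sheaf is geometric, being a direct summand of the relative cohomology of a fiber power of the universal abelian scheme.

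\begin{Theorem}\label{thm:Ag}
Let $Z$ be a subvariety of codimension $c\geq1$ in $A_{g,m}$.
\begin{enumerate}
\item If $6c+4\leq g$, then the image of $\Pic(Z)_{\QQ}$ in $\Pic(Z^{\nu})_{\QQ}$ is one-dimensional and spanned by $\lambda$. The same holds for subvarieties of codimension $c$ in $A_g$.
\item If $(c+1)i+4c<g$, then the image of $H^i(Z)$ in $\IH^i(Z)$ is isomorphic to $H^i(A_{g,m})$, which is the part of degree $i$ of the polynomial ring
\[
\Ql[\ch_1(\mathbb{E}),\ch_3(\mathbb{E}),\ch_5(\mathbb{E}),\dots].
\]
\item If $2i+4c<g$ and $V$ is attached to a non-trivial irreducible representation of $\Sp_{2g}$, then $H^i(Z,V)\to \IH^i(Z,V)$ is zero. This also holds for $V=\Ql$ if $i$ is odd.
\end{enumerate}
\end{Theorem}

We first recall the known facts about the ambient space.

\begin{Lemma}\label{lem:Borel}
Let $g\geq3$, and let $k$ have arbitrary characteristic.
\begin{enumerate}
\item $H^*(A_{g,m})$ is polynomial up to degree $g-1$, on the generators $\ch_{2j-1}(\mathbb{E})$.
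\item $H^i(A_{g,m},V)=0$ for $i<g$, if $V$ is attached to a non-trivial irreducible representation of $\Sp_{2g}$.
\item $A_{g,m}$ has a projective compactification on which $\lambda$ extends to an ample line bundle, and whose boundary has codimension $g$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Over $\CC$, (1) and (2) are Borel's theorems on the cohomology of subgroups of finite index in $\Sp_{2g}(\ZZ)$ \cite{Bo}; for the range $i<g$, see \cite{Ts}.

Over $\ZZ[1/m\ell,\zeta_m]$, the moduli scheme has a smooth proper toroidal compactification whose boundary is a relative normal crossing divisor \cite[Chapter~IV, Theorem~6.7]{FC}. The base has generic characteristic zero, so lisse sheaves are tamely ramified along this divisor. Their direct images on the base are therefore lisse and commute with base change \cite{Il}. The resulting specialization isomorphisms respect products and Chern classes. This carries (1) and (2) over to $k$.

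For (3), take the minimal compactification \cite[Chapter~V, Theorem~2.5]{FC}. Its boundary has dimension $g(g-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ag}]
By Lemma~\ref{lem:Borel}, we are in the situation of \S\ref{ss:boundary} with $X=A_{g,m}$, $b=g$, $N=g-1$, and $H$ a power of $\lambda$. Thus (2) and (3) are special cases of Theorem~\ref{thm:coh}.

For (1), note that $\lambda$ spans $H^2(A_{g,m})$. By Theorem~\ref{thm:pic}, it spans the image of $\Pic(Z)_{\QQ}$ in $\Pic(Z^{\nu})_{\QQ}$. The boundary of $Z$ in the minimal compactification has codimension at least $g-c\geq2$ in the closure of $Z$. So $Z$ contains a complete curve, and $\lambda$ is not torsion on $Z^{\nu}$.

Finally, let $Z$ be a subvariety of $A_g$. The morphism $A_{g,m}\to A_g$ is finite and surjective, so some subvariety $Z'\subset A_{g,m}$ of codimension $c$ maps onto $Z$. A line bundle on $Z$ pulls back to a line bundle on $Z'$, and hence to a rational multiple of $\lambda$ on $Z'^{\nu}$. Now $Z'^{\nu}\to Z^{\nu}$ is a finite surjection of normal varieties. Taking norms shows that $\Pic(Z^{\nu})_{\QQ}\to\Pic(Z'^{\nu})_{\QQ}$ is injective \cite[Lemma~3.3]{Mo}, and (1) follows for $Z$.
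\end{proof}

\begin{Corollary}\label{cor:Ag}
Let $Z$ be a normal subvariety of codimension $c\geq1$ in $A_{g,m}$.
\begin{enumerate}
\item If $Z$ is smooth and $6c+4\leq g$, then the cycle map $\Pic(Z)\otimes\Ql\to H^2(Z)$ is bijective.
\item If $4c<g$, then the preimage of $Z$ in $A_{g,m'}$ is irreducible for every multiple $m'$ of $m$ invertible in $k$.
\item If $4c+2<g$, then the universal abelian scheme has only finitely many sections over $Z$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Both spaces have the basis $\lambda$, by Theorem~\ref{thm:Ag}(1) and (2).

(2) The preimage is \'etale over $Z$, hence normal, so its components are disjoint. Each has a non-zero class in $H^{2c}(A_{g,m'})$ by Lemma~\ref{lem:nondeg}. The classes of two distinct components would have product zero in degree $4c\leq g-1$, which Lemma~\ref{lem:Borel}(1) excludes.

(3) Let $V$ be the rational Tate module of the universal abelian scheme. As $Z$ is normal, $H^i(Z,V)\to H^i(Z_{reg},V)$ is injective for $i=0,1$. This map factors through $\IH^i(Z,V)$, so $H^0(Z,V)=H^1(Z,V)=0$ by Theorem~\ref{thm:Ag}(3). The vanishing of $H^0$ shows that the generic fiber has no constant part. Hence the group of sections is finitely generated, by the Lang--N\'eron theorem. The Kummer sequence embeds its tensor product with $\Ql$ in $H^1(Z,V)$, so its rank is zero.
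\end{proof}

\begin{Remark}\label{rem:sharp}
Over $\CC$, the product $A_{1,m}\times A_{g-1,m}$ is a component of the fixed locus of an involution of $A_{g,m}$. It is a smooth subvariety of codimension $g-1$ with non-zero $H^1$, and for large $m$ its $\QQ$-Picard group has infinite dimension. So, for fixed $i$, the bounds on $c$ under which Theorem~\ref{thm:Ag} describes the Picard group and the cohomology up to degree $i$ can be improved by at most a constant factor.
\end{Remark}

\begin{Remark}
Only Lemma~\ref{lem:Borel} is particular to $A_{g,m}$. For example, let $X$ be a smooth compact quotient of the symmetric domain of $\operatorname{SU}(p,q)$, with $p\leq q$. In degrees below the real rank $p$, its cohomology is that of the Grassmannian of $p$-planes in $\CC^{p+q}$ \cite{BW}. Hence Theorem~\ref{thm:coh} applies to $X$ with $N=p-1$.
\end{Remark}

\appendix
\section{The case of the moduli space of curves}

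Let $g\geq4$, and let $X\subset M_g$ be the locus of complex curves without non-trivial automorphisms. Its complement in the moduli stack has codimension $g-2$. By Harer's stability theorem and the theorem of Madsen--Weiss \cite{MW}, $H^*(X)$ is polynomial up to degree $N=\lfloor(2g-2)/3\rfloor$, on the classes $\kappa_j$; see \cite{Wa} for this range.

\begin{Proposition}
Let $Z\subset X$ be a subvariety of codimension $c\geq1$ whose class $e$ is non-zero, and let $(c+1)i+4c\leq N$. For every $\alpha\in H^i(Z)$, there is a unique polynomial $\tau$ of degree $i$ in the classes $\kappa_j$ such that
\[
\iota(\alpha\cdot y)=\tau\cdot\iota(y)\qquad\text{for all $y\in H^j_Z(X)$ with $i+j+2c\leq N$}.
\]
\end{Proposition}

\begin{proof}
Take $\tau$ as in Lemma~\ref{lem:div}. Lemma~\ref{lem:key} gives $e\tau\cdot\iota(y)=e\cdot\iota(\alpha\cdot y)$, and $e$ can be cancelled in this degree. Uniqueness follows by taking $y=[Z]$.
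\end{proof}

To conclude that $\alpha$ itself is tautological, one would need Lemma~\ref{lem:nondeg}. The boundary of the Satake compactification of $M_g$ has codimension $2$, so that lemma does not apply. We do not know whether every normal subvariety of small codimension in $M_g$ has $\QQ$-Picard group $\QQ\lambda$.

\end{document}
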